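\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\T{\mathcal{T}}
\newcommand\Sphere{\mathbb{S}^2}
\newcommand\one{\mathbf{1}}
\newcommand\sm{\setminus}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Thurston equivalence is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that deciding whether two postcritically finite branched covers of the sphere are Thurston equivalent is a PSPACE-complete problem. The upper bound follows from a peak reduction theorem: two equivalent maps are connected by elementary conjugations through maps of polynomial size, uniformly in the degree and the number of marked points. We also show that equivalence to a rational map can be decided in polynomial space.
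\end{abstract}

\tableofcontents

\section{Introduction}

A postcritically finite branched cover of $\Sphere$, or Thurston map, is described up to isotopy by a finite amount of data. Thurston's theorem \cite{DH} tells when it is equivalent to a rational map. Pilgrim \cite{P,P1} showed that an obstructed map decomposes along a canonical multicurve. Selinger \cite{S} characterized this multicurve topologically, and proposed to use the characterization to decide algorithmically whether two Thurston maps are equivalent.

This has since been done. Bonnot, Braverman and Yampolsky \cite{BBY} had treated unobstructed maps. Selinger and Yampolsky \cite{SY} made the canonical decomposition computable. Bartholdi and Dudko \cite{BD}, and by another method Rafi, Selinger and Yampolsky \cite{RSY}, proved that Thurston equivalence is decidable. There are quantitative results in special situations: bounds on obstructions of nearly Euclidean maps \cite{FPP}, and efficient algorithms for erasing marked points and for expanding and torus maps \cite{BD3}. To our knowledge, neither an upper nor a lower bound was known for the complexity of the general problem. The analogy with mapping classes suggests that it might be low, since conjugacy in the mapping class group of a fixed surface is in NP \cite{Tao}.

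In this article we determine the complexity. \emph{Thurston equivalence is PSPACE-complete} (Theorem~\ref{thm:main}). The degree and the number of marked points are part of the input. The upper bound holds for all Thurston maps, even in a compressed encoding. The lower bound holds for uncompressed maps with hyperbolic orbifold, simple critical points and no extra marked points. Hence there is no polynomial time algorithm unless $\mathrm{P}=\mathrm{PSPACE}$, and there are no short certificates of equivalence unless $\mathrm{NP}=\mathrm{PSPACE}$. We also prove that \emph{equivalence to a rational map is decidable in polynomial space} (Theorem~\ref{thm:rational}).

The upper bounds come from a topological statement (Theorem~\ref{thm:peak}). \emph{Two equivalent Thurston maps are connected by elementary conjugations through maps whose size is bounded by a universal polynomial in the two given sizes.} It is analogous to Whitehead's peak reduction in free groups, and to the connectivity of level sets of displacement in Outer space \cite{FM}. The resulting algorithm simply searches among the conjugates of polynomial size.

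The proof has the same outline as those in \cite{BD,RSY}: decompose the map, treat the pieces, and account for twisting along the cutting curves. The new point is to do this with polynomial bounds. We follow Thurston's iteration, but never estimate how long it takes. We bound only how far the surface can degenerate before an obstruction appears.

For the lower bound we make a Thurston map simulate a reversible circuit. The memory is the monodromy over a disc, and the program is a pseudo-Anosov braid acting on that disc. Computing by braiding pairs of group elements is an idea from \cite{OP,KS}, and the use of commutators for conjunction follows \cite{Ba}. Here the cover must have genus zero, which calls for a different encoding, by trees of transpositions.

We do not settle whether equivalence can be decided in polynomial time when the degree and the number of marked points are fixed. Nor do we give a lower bound for recognizing rational maps.

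\section{Basic definitions}
\label{sec:basic}

A \emph{marked sphere} is an oriented sphere with a finite set of at least three marked points. A \emph{cover} of marked spheres is an orientation-preserving branched cover that sends marked points to marked points and whose critical values are marked. Degree one is allowed, so forgetting marked points is a special case. A \emph{Thurston map} is a self-cover $f$ of $(\Sphere,Q)$ of degree $d\ge2$. We write $f\simeq g$ if $f=g\circ h$ with $h$ isotopic to the identity relative to $Q$.

We take $Q$ to be the set of $n$-th roots of unity and assume $n\ge4$; with fewer marked points our questions reduce to comparing monodromies. Let $\Mod$ be the mapping class group, which may permute $Q$. The maps $f$ and $g$ are \emph{Thurston equivalent} if $g\simeq a^{-1}fa$ for some $a\in\Mod$.

A \emph{necklace} on a marked sphere is a Jordan curve through all marked points, up to isotopy relative to them. The marked points divide it into \emph{edges}. Let $C_*$ be the unit circle. The \emph{elementary} mapping classes are the half twists in the edges of $C_*$, their inverses, and the $2n$ symmetries of $(C_*,Q)$. They generate $\Mod$.

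The graph $f^{-1}(C_*)$ cuts the sphere into $2d$ polygons. Draw the necklace $C_*$ so that away from $Q$ it is transverse to this graph and avoids the vertices. A \emph{code} of $f$ consists of the labelled cell decomposition and, for each polygon, the numbers of arcs of the necklace joining any two of its sides or corners. A code determines $f$ up to $\simeq$. The numbers are written in binary unless we say otherwise. A unary code is the same thing as an explicit drawing.

Let $I(f)$ be the least number of common points of the necklace and the graph in such a drawing. The \emph{size} of $f$ is
$$\|f\|=n+d+\log I(f).$$
It is polynomially equivalent to the length of a shortest code.

\medskip\noindent
{\bf Convention.} A quantity is \emph{controlled} if it is bounded by a universal polynomial in $n$, $d$ and the quantities assumed to be controlled in the statement at hand. It is \emph{moderate} if it is at most the exponential of a controlled quantity. We compose such bounds only a bounded number of times. The one exception is Proposition~\ref{prop:reach}, where we check that the errors add.

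\medskip
A \emph{curve} is an isotopy class of simple closed curves with at least two marked points on each side. A \emph{multicurve} is a set of disjoint curves. For curves $\gamma,\delta$, let $M(\gamma,\delta)$ be the sum of $1/\deg(f|_{\delta'})$ over the components $\delta'$ of $f^{-1}(\delta)$ isotopic to $\gamma$. If it is positive, we call $\gamma$ a \emph{preimage} of $\delta$. A multicurve $\Gamma$ is \emph{invariant} if it contains all preimages of its curves. It is \emph{completely invariant} if, in addition, each of its curves is such a preimage.

A multicurve $\Gamma$ is an \emph{obstruction} if the restriction $M_\Gamma$ of $M$ has spectral radius at least $1$. An obstruction is \emph{simple} if $M_\Gamma v\ge v$ for some $v>0$. Equivalently, each of its curves is obtained by taking preimages within $\Gamma$ from an obstruction with irreducible matrix. We call $\Gamma$ \emph{admissible} if it is completely invariant and is either empty or a simple obstruction. Every invariant obstruction contains a non-empty admissible multicurve.

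Cut along $\Gamma$ and collapse each boundary curve to a marked point. The result is a union $\Sigma_\Gamma$ of marked spheres. If $\Gamma$ is completely invariant, each of these spheres corresponds to one component of $\Sphere\sm f^{-1}(\Gamma)$, up to discs with at most one marked point. So $f$ induces a self-map $f_\Gamma$ of $\Sigma_\Gamma$ that is a cover on each sphere \cite{P1}. Precomposing $f$ with a product of Dehn twists along $\Gamma$ (a \emph{multitwist}) changes neither $f_\Gamma$ nor $M_\Gamma$.

By a \emph{system} we mean a map $f_\Gamma$ or its restriction to a cycle of spheres. A system has at most $n$ spheres, each with at most $n$ marked points, and its multicurves have fewer than $n$ curves. All the notions above apply to systems. If $\Gamma$ is admissible for $f$ and $\Delta$ is admissible for $f_\Gamma$, then $\Gamma\cup\Delta$ is admissible for $f$, and $(f_\Gamma)_\Delta=f_{\Gamma\cup\Delta}$.

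\section{The pullback map and terminal multicurves}

Let $\T(S)$ be the Teichm\"uller space of a marked sphere $S$, with the metric $\dist=\frac12\log K$. For a union of spheres we take the product, with the maximum metric. Two points are \emph{near} if their distance is controlled. A cover $F$ induces a $1$-Lipschitz pullback map $\sigma_F$, and mapping classes act by $ax=\sigma_{a^{-1}}x$. The \emph{displacement} of $x$ under a self-cover $F$ is $\dist(x,\sigma_Fx)$. It does not increase along an orbit. For background see \cite{H}.

We write $\Ext_x(\gamma)$ for extremal length. The \emph{modulus} $m_x(\gamma)=1/\Ext_x(\gamma)$ is the largest modulus of an annulus in the class $\gamma$. We use Kerckhoff's formula \cite{Ke} and the intersection inequality:
\begin{equation}\label{eq:ext}
e^{2\dist(x,y)}=\sup_\gamma\frac{\Ext_y(\gamma)}{\Ext_x(\gamma)},\qquad
i(\gamma,\delta)^2\le\Ext_x(\gamma)\Ext_x(\delta).
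\end{equation}
In particular, curves of modulus at least $2$ are disjoint. If $\gamma$ has hyperbolic length $l$, then $m_x(\gamma)\le\pi/l$, and the standard collar of $\gamma$ has modulus greater than $\pi/l-1$. Collars of disjoint curves are disjoint.

The \emph{depth} of $x$ is
$$\mu(x)=\log\max\bigl(2,\ \sup\nolimits_\gamma m_x(\gamma)\bigr).$$
It is a $2$-Lipschitz function. The following is a form of the basic estimate of \cite{DH}.

\begin{lemma}\label{lem:DH}
Let $F$ be a cover of degree at most $d$ onto a sphere with at most $n$ marked points. For every $R\ge2$,
$$m_{\sigma_Fx}(\gamma)\le\sum_{m_x(\delta)\ge R}M(\gamma,\delta)\,m_x(\delta)+3ndR .$$
In particular, $\mu(\sigma_Fx)\le\mu(x)+\log(3nd)$.
\end{lemma}

\begin{proof}
Cut the extremal annulus of $\gamma$ along the circles through the preimages of marked points. This gives at most $nd+1$ annuli. They are pairwise non-homotopic in the complement of those preimages.

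Suppose one of them has modulus $a>R+1$. Its geodesic in that complement has length at most $\pi/a<\pi/3$. Hence it covers a simple geodesic $\delta$, say with degree $k$, and $m_x(\delta)\ge ka-1\ge R$. Thus $a\le m_x(\delta)/k+1$. Summing over the annuli gives the inequality. For the last claim, let $R$ decrease to $e^{\mu(x)}$.
\end{proof}

The \emph{canonical obstruction} $\Gamma_f$ consists of the curves whose moduli tend to infinity along the orbits of $\sigma_f$. A \emph{$(2,2,2,2)$-map} is a Thurston map with that orbifold signature; it may have extra marked points. It lifts to a torus, and acts on the homology of the torus by a matrix $A$, defined up to sign. A curve is \emph{balanced} for such a map if it has two postcritical points on each side. We rely on three known theorems.

\begin{theorem}[{Selinger \cite[Corollary 5.4 and Theorem 5.6]{S}}]\label{thm:S}
Let $f$ be a Thurston map.
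\begin{itemize}
\item[i.] $\Gamma_f$ is the smallest admissible multicurve $\Gamma$ such that every first-return map of $f_\Gamma$ of degree greater than one has empty canonical obstruction.
\item[ii.] If $f$ is not a $(2,2,2,2)$-map, then $\Gamma_f=\emptyset$ if and only if $f$ has no obstruction.
\item[iii.] If $f$ is a $(2,2,2,2)$-map, then $\Gamma_f=\emptyset$ if and only if the eigenvalues of $A$ are equal or non-integer and all curves of all simple obstructions are balanced.
\end{itemize}
\end{theorem}

\begin{theorem}[Marked Thurston's Theorem \cite{DH,BCT}]\label{thm:T}
If $f$ is not a $(2,2,2,2)$-map and has no obstruction, then $\sigma_f$ has a unique fixed point, and it attracts every orbit.
\end{theorem}

\begin{theorem}[Selinger--Yampolsky \cite{SY}]\label{thm:SY}
Let $f$ be a $(2,2,2,2)$-map such that $A$ has no eigenvalue of absolute value $1$. If $f$ has no Levy cycle, then it is equivalent, with its marked points, to a quotient of an affine map of $\R^2$ by the group $\Z^2\rtimes\{\pm1\}$.
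\end{theorem}

Here a \emph{Levy cycle} is a cyclically ordered multicurve in which each curve is a degree one preimage of the next. It is a simple obstruction.

Call an admissible multicurve $\Gamma$ \emph{terminal} if every first-return map of $f_\Gamma$ is periodic, pseudo-Anosov, or a Thurston map with empty canonical obstruction. This property survives precomposition of $f$ with a multitwist along $\Gamma$.

\begin{proposition}\label{prop:terminal}
There is a smallest terminal multicurve $\Gamma_f^*$, and it contains $\Gamma_f$.
\end{proposition}

\begin{proof}
Add to $\Gamma_f$ the canonical reduction systems of the degree one cycles of $f_{\Gamma_f}$, together with all their iterated preimages. The result is terminal.

Any terminal $\Gamma$ contains $\Gamma_f$ by Theorem~\ref{thm:S}. It cuts the degree one cycles into periodic and pseudo-Anosov pieces, so it contains their canonical reduction systems \cite{BLM}. Being invariant, it contains the preimages too.
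\end{proof}

\section{Necklaces}

In this section we translate between combinatorics and Teichm\"uller geometry. The usual comparison theorems have constants that depend on $n$ in an unspecified way, so we prove what we need.

A necklace $C$ defines a point $x_C$ of Teichm\"uller space, in which $C$ is a circle and the marked points are equally spaced on it. We apply the words near, depth and displacement to necklaces through $x_C$, and put $x_*=x_{C_*}$. For an edge $e$, let $\nu_e$ be the boundary of a neighborhood of $e$. Then $i(\gamma,C)=\frac12\sum_ei(\gamma,\nu_e)$. Spheres with three marked points are trivial in what follows.

\begin{lemma}\label{lem:ext}
Let $C$ be a necklace on a sphere with at most $n$ marked points.
\begin{itemize}
\item[i.] If $F$ is a cover of this sphere, of any degree, and $\gamma$ crosses $F^{-1}(C)$ in $k$ points, then $\Ext_{\sigma_Fx_C}(\gamma)\le nk^2$.
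\item[ii.] For all $\gamma$ and $x$ we have $i(\gamma,C)^2\le n^3\Ext_{x_C}(\gamma)$ and $e^{2\dist(x,x_C)}\le n^3\max_e\Ext_x(\nu_e)$. In particular, $C$ has controlled depth.
\item[iii.] Two necklaces are near if and only if they can be drawn with a moderate number of crossings.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The surface $\sigma_Fx_C$ is tiled by unit hemispheres. Space the crossings evenly on each edge. They are then at least $\epsilon=2\pi/(n(k+1))$ from each other and from the vertices. Draw the arcs of $\gamma$ as semicircles orthogonal to the edges. The concentric semicircles within distance $\epsilon/2$ fill an embedded annulus of width $\epsilon$ by curves of length at most $\pi k$. Hence $\Ext(\gamma)\le\pi k/\epsilon\le nk^2$.

(ii) By (\ref{eq:ext}), $i(\gamma,C)^2\le\frac{n^2}4\Ext_x(\gamma)\max_e\Ext_x(\nu_e)$. By (i), we have $\Ext_{x_C}(\nu_e)\le4n$ and $\Ext_{x_C}(\gamma)\le n\,i(\gamma,C)^2$. Both inequalities follow.

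(iii) A moderate number of crossings implies nearness by (i) and (ii). Conversely, if $C$ and $C'$ are near, the numbers $i(\nu_e,\nu_{e'})$ are moderate by (\ref{eq:ext}). They bound the intersection numbers of the edges $e,e'$, which geodesic representatives realize simultaneously.
\end{proof}

Let a tree contain all the marked points. The \emph{necklace around the tree} is the boundary of a thin neighborhood of the tree, pushed in to touch each marked point once.

\begin{lemma}\label{lem:size}
A Thurston map $f$ has controlled size if and only if $x_*$ has controlled displacement under $f$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ext}, a necklace that crosses $f^{-1}(C_*)$ a moderate number of times is near $\sigma_fx_*$. This proves one direction.

For the other, let $C$ be the necklace around a spanning tree of $f^{-1}(C_*)$. It crosses the graph $O(nd)$ times, so it is near $\sigma_fx_*$, and hence near $C_*$. Draw $C_*$ with a moderate number of crossings with $C$. Push its arcs into the two collars of $C$, so that each arc runs at most once around. Each arc then crosses the graph $O(nd)$ times.
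\end{proof}

\begin{lemma}\label{lem:monotone}
\begin{itemize}
\item[i.] Every point of controlled depth is near a necklace.
\item[ii.] If $bx_*$ is near $x_*$, then $b$ is a product of elementary classes such that $b'x_*$ is near $x_*$ for every initial subproduct $b'$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Represent $x$ by a configuration $p_1,\dots,p_{n-1},\infty$. Arrange that the $p_j$ lie in the closed unit disc, have diameter $1$, and have increasing real parts. The \emph{monotone necklace} is the graph of a function over the real axis through these points. We claim that it is near $x$.

Let $\epsilon=|p_i-p_j|$ be the least distance between two of the points. Circles through marked points cut $\{\epsilon<|z-p_i|<1/2\}$ into at most $n$ essential annuli. So $\log(1/(2\epsilon))\le2\pi ne^{\mu(x)}$, and $\log\log(n/\epsilon)$ is controlled.

Move $p_{n-1},\dots,p_1$ in turn. The point $p_j$ goes horizontally to the right until its real part is $j+2$, and then vertically to the real axis. The monotone necklace does not change. The Teichm\"uller length of each motion is at most its hyperbolic length in the complement of the other points.

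Let $r_i$ be the distances from the starting position of $p_j$ to the other finite points. After travelling horizontally a distance $s$, it is at least $\max(s,r_i)$ from $p_i$ if $i<j$, and at least $1$ from $p_i$ if $i>j$. Hence the vertical part, and the parts where $s\ge1/2$, $s\le\min r_i$ or $r_i/2\le s\le2r_i$, have total length $O(n)$. Each of the remaining parts is a radial segment in a round annulus free of marked points. The annulus has ratio $O(n/\epsilon)$, and the segment stays a factor $2$ from its boundary. So its length is $O(\log\log(n/\epsilon))$.

The whole motion therefore has controlled length. It ends at $\{3,\dots,n+1,\infty\}$, where $\Ext(\nu_e)=O(n)$ for all $e$. Lemma~\ref{lem:ext}(ii) proves the claim.

(ii) The geodesic from $x_*$ to $bx_*$ has controlled depth. Represent it by a path of configurations with one point at $\infty$, starting and ending on the real axis. Perturb it so that real parts coincide finitely often, one pair at a time. The monotone necklace changes from $C_*$ to $bC_*$ by half twists in its edges. It stays near $C_*$ by the claim. Finally, a mapping class that preserves $C_*$ is one of its symmetries.
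\end{proof}

A necklace $C$ is \emph{adapted} to $\Gamma$ if it crosses each curve of $\Gamma$ twice. It then induces a necklace $C/\Gamma$ on $\Sigma_\Gamma$, that is, one on each sphere.

We also define a projection $p_\Gamma$ to $\T(\Sigma_\Gamma)$. For each component of the complement of $\Gamma$, keep its marked points and one chosen marked point in each complementary disc, and forget the others. This map is $1$-Lipschitz. By Lemma~\ref{lem:DH} it raises depth by at most $\log(3n)$. If $C$ is adapted, then $p_\Gamma x_C$ is near $C/\Gamma$ by Lemma~\ref{lem:ext}, since the curves $\nu_e$ of $C/\Gamma$ cross $C$ twice.

The next two lemmas hold equally for unions of spheres and for systems.

\begin{lemma}\label{lem:adapted}
\begin{itemize}
\item[i.] If $x$ has controlled depth and the curves of $\Gamma$ have modulus at least $1$, then $x$ is near a necklace adapted to $\Gamma$.
\item[ii.] If $C$ is adapted and a necklace $E$ is near $C/\Gamma$, then $E=C'/\Gamma$ for some adapted $C'$ near $C$.
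\item[iii.] If $C/\Gamma=C'/\Gamma$, then $tC'$ is near $C$ for some multitwist $t$ along $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The point $x$ is near some necklace $C$, and $\Gamma$ crosses $C$ a moderate number of times. Choose a point on each curve of $\Gamma$. Each component of the complement of $\Gamma$ is cut by $C$ into cells. Take a spanning tree of the dual graph, and add legs to the marked points and to the chosen boundary points. These trees form one tree, which crosses each curve of $\Gamma$ once and crosses $C$ a moderate number of times. Take the necklace around it.

(ii) Draw $E$ with a moderate number of crossings with $C/\Gamma$. Open each node into an annulus, and connect the two strands of $E$ across it with less than a full turn.

(iii) The necklaces can be made to agree outside annuli around $\Gamma$. In each annulus they differ by a number of half turns, and a multitwist removes all but at most one.
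\end{proof}

\begin{lemma}\label{lem:pinch}
There is an absolute constant $c$ with the following property. If $\Gamma$ is completely invariant and $m_x(\gamma)\ge2d$ for all $\gamma\in\Gamma$, then
$$\dist(p_\Gamma\sigma_fx,\ \sigma_{f_\Gamma}p_\Gamma x)\le c.$$
\end{lemma}

\begin{proof}
Fix a sphere $S$ of $\Sigma_\Gamma$. Let $U$ be the component of the complement of $\Gamma$ in $x$ that corresponds to $f_\Gamma(S)$, enlarged by the collars of its boundary curves. Let $U'$ be the component of $f^{-1}(U)$ that corresponds to $S$. The ends of $U'$ are disjoint annuli of modulus at least $1$ without marked points. The $S$-coordinates of both points in the statement are obtained from $U'$ by filling each end with a disc containing at most one marked point.

For each end, uniformize the two discs formed by the annulus and a filling. Send the marked point, or any point of the filling if there is none, to $0$. By Gr\"otzsch's theorem the annulus contains a definite neighborhood of the unit circle in both discs. By reflection and Koebe's theorem, the correspondence between the two unit circles is uniformly bi-Lipschitz. Extend it radially. Together with the identity on the rest of $U'$, this gives a uniformly quasiconformal map in the right isotopy class.
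\end{proof}

\begin{proposition}\label{prop:glue}
Let $\Gamma$ be completely invariant for $f$, and let $C_*$ be adapted to $\Gamma$. Then $C_*/\Gamma$ has controlled displacement under $f_\Gamma$ if and only if $f\simeq u\circ t$, where $u$ has controlled size and $t$ is a multitwist along $\Gamma$.
\end{proposition}

\begin{proof}
The construction in Lemma~\ref{lem:ext}(i) gives disjoint annuli around $\Gamma$ in $x_*$, with moduli at least inverse polynomial in $n$. Stretch them to obtain a point $x$ near $x_*$ to which Lemma~\ref{lem:pinch} applies. Then $p_\Gamma\sigma_fx$ is near $\sigma_{f_\Gamma}x_{C_*/\Gamma}$, whatever the size of $f$.

If $f\simeq ut$, apply this to $u$, and use $u_\Gamma=f_\Gamma$ and Lemma~\ref{lem:size}.

Conversely, $\sigma_fx$ has controlled depth, and the curves of $\Gamma$ have modulus at least $2$ there. So $\sigma_fx$ is near an adapted necklace $C$. By assumption, $C/\Gamma$ is near $C_*/\Gamma$. Lemma~\ref{lem:adapted}(ii) and (iii) give a multitwist $t$ with $tC$ near $C_*$. Thus $\sigma_{ft^{-1}}x_*=t\sigma_fx_*$ is near $x_*$, and $u=ft^{-1}$ has controlled size.
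\end{proof}

\section{Degeneration with polynomial bounds}

Let $F$ be a system, and write $\sigma=\sigma_F$. The letter $P$ denotes a universal polynomial.

\begin{lemma}\label{lem:gap}
Let $z$ have displacement at most $L$, and let $r\ge2$. Any set of curves of modulus at least $r(de^{2L})^n$ at $z$, together with all their iterated preimages, is an invariant multicurve with all moduli at least $r$. The same holds for a homeomorphism, with $d=1$.
\end{lemma}

\begin{proof}
A preimage $\gamma'$ of $\gamma$ satisfies $m_z(\gamma')\ge e^{-2L}m_{\sigma z}(\gamma')\ge m_z(\gamma)/(de^{2L})$. So the preimages of order at most $n$ have modulus at least $r$, and they are disjoint. There are fewer than $n$ of them. Hence the sets of preimages of order at most $j$ stabilize before $j=n$.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $z$ have displacement at most $L$, and let $r\ge2$. Follow the orbit $z_k=\sigma^kz$ until the first time, if any, at which some non-empty admissible multicurve has all its moduli at least $r$. Up to and including that time,
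$$\mu(z_k)\le\mu(z)+\log r+P(n,d,L).$$
\end{lemma}

\begin{proof}
Put $R=r(de^{2L})^n$. Let $v_k$ be the vector, indexed by all curves, that records those moduli at $z_k$ which are at least $R$ and is zero elsewhere. Its support generates an invariant multicurve $\Delta_k$, as in Lemma~\ref{lem:gap}. Before the stopping time, $\Delta_k$ is not an obstruction.

The entries of $M_{\Delta_k}$ are multiples of $1/d!$ and are at most $d$. Hence $|\det(I-M_{\Delta_k})|\ge(d!)^{-n}$. By Cramer's rule, the entries of
$$u=(I-M_{\Delta_k})^{-1}\one=\sum_{j\ge0}M_{\Delta_k}^j\one$$
lie between $1$ and $B=(d!)^n(n+1)!\,(d+1)^n$. Since $M_{\Delta_k}u=u-\one\le(1-1/B)u$ and $\Delta_k$ is invariant,
$$\|M^j\one_{\Delta_k}\|_\infty\le B(1-1/B)^j\qquad(j\ge0).$$

Lemma~\ref{lem:DH} gives $v_{k+1}\le Mv_k+3ndR\,\one_{\Delta_{k+1}}$. Therefore
$$v_k\le e^{\mu(z)}M^k\one_{\Delta_0}+3ndR\sum_{j=1}^kM^{k-j}\one_{\Delta_j}.$$
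Each term involves only one multicurve, so it does not matter that different $\Delta_j$ may cross. Before the stopping time we get $\|v_k\|_\infty\le Be^{\mu(z)}+3ndRB^2$. The last step raises the depth by at most $2L$.
\end{proof}

For a homeomorphism, iteration makes no progress. We replace it by the descent of Bers \cite{Bers}.

\begin{lemma}\label{lem:bers}
Let $h$ be a homeomorphism of a sphere with at most $n$ marked points. Let $w$ have displacement at most $L$, and let $r\ge2$. There is a finite sequence starting at $w$, with steps of length at most $L+1$, along which the displacement is at most $L$ and the depth is at most $\mu(w)+\log r+P(n,L)$. It ends at a fixed point, or on an invariant geodesic line, or at a point where a non-empty invariant multicurve has all its moduli at least $r$.
\end{lemma}

\begin{proof}
Let $U$ be the set of points reachable from $w$ by such steps, keeping the displacement at most $L$. If $U$ has a point of depth greater than $\log r+2nL$, take a sequence leading to it and stop at the first such point. Lemma~\ref{lem:gap} applies there.

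Otherwise take $w_j\in U$ with displacement tending to its infimum on $U$. By Mumford's compactness theorem we may assume $w_j=a_jy_j$, where the $a_j$ are mapping classes and $y_j\to y$. By proper discontinuity we may assume that $a_j^{-1}ha_j$ is constant. Then for large $j$ the point $w'=a_jy$ lies in $U$ and attains the infimum.

Suppose $w'$ is not fixed, and let $w''$ be the midpoint of $[w',hw']$. Its displacement is at most that of $w'$, so $w''\in U$ and the two are equal. Hence $hw'$ lies on $[w'',hw'']$, and the translates of $[w',hw']$ form a geodesic line.
\end{proof}

Recall from \cite{Bers} that $h$ has a fixed point exactly when it is periodic. It translates along a line exactly when it is pseudo-Anosov, and the line is then unique.

Call a point \emph{tame} if its depth and displacement are controlled. Two points are \emph{joined} if they are the ends of a finite sequence of tame points, each near the next. We place no bound on the length of the sequence.

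\begin{proposition}\label{prop:connected}
If $\Gamma$ is terminal, then any two points that are tame for $f_\Gamma$ are joined.
\end{proposition}

\begin{proof}
Choose one sphere in each cycle. Given complex structures $w$ on the chosen spheres, define $\hat w\in\T(\Sigma_\Gamma)$ by pulling back to every other sphere under the first iterate that lands on a chosen one. This takes at most $n$ steps. By Lemma~\ref{lem:DH}, $\hat w$ is tame if $w$ is tame for the first-return maps. Conversely, if $z$ is tame, then its chosen coordinates $w$ are tame and $z$ is near $\hat w$.

So it is enough to join two points $w,w'$ that are tame for one first-return map $G\colon S\to S$. Let $L$ bound their displacements. Note that a non-empty admissible multicurve of the cycle meets $S$ in a simple obstruction for $G$.

{\bf Case I.} $G$ is a Thurston map but not a $(2,2,2,2)$-map. It has no obstruction, by Theorem~\ref{thm:S}. Lemma~\ref{lem:orbit}, applied to the cycle, shows that the orbits of $w$ and $w'$ are tame. They have the same limit by Theorem~\ref{thm:T}.

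{\bf Case II.} $G$ is pseudo-Anosov. By Lemma~\ref{lem:bers}, both points are joined to the invariant line. The displacement is constant on this line. Its depth is controlled by Lemma~\ref{lem:gap}, since $G$ has no non-empty invariant multicurve.

{\bf Case III.} $G$ is periodic. Realize it by a rotation of order $k\le n$. The point $w$ is near a necklace $C$, and the necklaces $G^jC$ are near each other. Draw them geodesically in a $G$-invariant hyperbolic metric. Their union is an invariant connected graph with a moderate number of edges. Its barycentric subdivision is the preimage of a necklace under a $G$-invariant cover onto a sphere with three marked points. The complex structure pulled back by this cover is fixed by $G$, and is near $C$ by Lemma~\ref{lem:ext}. So we may assume that $w$ and $w'$ are fixed.

The fixed points of $G$ are the pullbacks of points of $\T(S/G)$. Here we mark the images of the marked points and, if $k>1$, of the two centers of rotation. Every curve in $S/G$ has an essential preimage, of degree at most $k$. Hence $w$ and $w'$ come from points of controlled depth. These are near necklaces, and any two necklaces are connected by a sequence of half twists in edges. Pull this sequence back and apply Lemma~\ref{lem:DH}.

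{\bf Case IV.} $G$ is a $(2,2,2,2)$-map, of degree $D\le d^n$. By Theorem~\ref{thm:S} the eigenvalues of $A$ are equal or non-integer, so neither has absolute value $1$. A Levy cycle would consist of balanced curves of a single slope, and would give an eigenvalue $\pm1$. By Theorem~\ref{thm:SY} we may therefore assume that $G$ is a quotient of an affine map.

Let $\HH$ be the Teichm\"uller space of the four postcritical points, and let $\pi\colon\T(S)\to\HH$ be the forgetful map. A point of $\HH$ is a Euclidean structure of covolume one on $\R^2$. This defines an isometric section $\iota$ of $\pi$. Both $\pi$ and $\iota$ intertwine $\sigma_G$ with the M\"obius transformation $\alpha$ given by $A$.

First we show that $\iota$ preserves controlled depth. Choose a basis of $\Z^2$ in which $\pi w$ is near the square structure. The entries of $A$ in this basis are moderate. Each marked point $X\in\R^2$ is preperiodic, so $(A^k\pm A^j)X\in\frac12\Z^2$ for some sign and some $j<k\le n$. This matrix is invertible. Hence all marked points lie in $\frac1q\Z^2$ for a moderate $q$. In the square structure of \emph{any} basis they are at least $1/q$ apart, so all moduli are $O(q^2)$. Every point of $\HH$ of controlled depth is near such a structure, and the assertion follows.

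Next choose a moderate $R\ge2De^{2L}$ that exceeds all moduli at $\pi w$ and $\pi w'$. The sets $\{m(\gamma)\ge R\}$ are disjoint horoballs in $\HH$. Suppose one of them contains a point of displacement at most $L$. The preimage of $\gamma$ has modulus at least $2$ there, so it has the same slope as $\gamma$. The eigenvalues of $A$ are then integers, hence equal. So $\alpha$ is parabolic or trivial, and preserves the horoball.

This has two consequences. The $\alpha$-orbits of $\pi w$ and $\pi w'$ avoid all the horoballs. Moreover, any two points of these orbits are joined in $\HH$. Indeed, the geodesic between them has displacement at most $L$ by convexity. Wherever it enters a horoball we follow the horocycle instead, and the displacement is constant there. Applying $\iota$, we see that $\iota\alpha^k\pi w$ and $\iota\alpha^k\pi w'$ are joined for every $k$.

It remains to join $w$ to $\iota\alpha^k\pi w$ for large $k$, and likewise for $w'$. Apply Lemma~\ref{lem:orbit} to the cycle, with $r=Re^{2nL}$. The stopping time never comes, for the obstruction would be balanced and would put some $\alpha^k\pi w$ in a horoball. So the orbit of $w$ is tame.

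Finally, $w$ is obtained from $\iota\pi w$ by a smooth motion of the extra marked points on a fixed flat surface. Under $\sigma_G^k$, the flat length of this motion is multiplied by $D^{-k/2}$. The marked points of $\iota\alpha^k\pi w$ stay uniformly apart. Hence $\dist(\sigma_G^kw,\iota\alpha^k\pi w)\to0$.
\end{proof}

\section{Peak reduction}

Two Thurston maps are \emph{linked} if they are connected by elementary conjugations through maps of controlled size. By Lemmas~\ref{lem:size} and~\ref{lem:monotone}(ii), a map $f$ of controlled size is linked to $b^{-1}fb$ whenever $bx_*$ is near $x_*$.

The previous section controls the pieces of a map, but not the twisting between them. To keep track of the twisting, define a \emph{route} for $f$ to be a sequence $(C_i,\Gamma_i)$, $0\le i\le\ell$, with $C_0=C_*$ and the following properties:
\begin{itemize}
\item the $\Gamma_i$ are completely invariant, and $\Gamma_i\subset\Gamma_{i+1}$;
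\item $C_i$ is adapted to $\Gamma_i$ and is near $C_{i+1}$;
\item $C_i/\Gamma_i$ has controlled displacement under $f_{\Gamma_i}$.
\end{itemize}

Number the curves of $\Gamma_\ell$ from $1$ to $k$. Choose $a_i\in\Mod$ with $a_iC_*=C_i$ and $a_0=1$, and put $b_i=a_i^{-1}a_{i+1}$. Let $\Delta_i=a_i^{-1}\Gamma_i$, with the inherited numbers. For $v\in\Z^k$ supported on these numbers, let $T_i^v$ be the corresponding multitwist along $\Delta_i$. By Proposition~\ref{prop:glue},
$$a_i^{-1}fa_i\simeq u_iT_i^{v_i}$$
with $u_i$ of controlled size. Call $(u_i,\Delta_i)$ the $i$-th \emph{state}, and $c_i=v_{i+1}-v_i$ the \emph{increment} of the $i$-th step.

\begin{lemma}\label{lem:states}
The number of distinct states of a route is moderate, and so are the increments. If $v$ is moderate, then $u_iT_i^v$ has controlled size and is linked to $u_{i+1}T_{i+1}^{v+c_i}$.
\end{lemma}

\begin{proof}
The map $u_i$ has a code of controlled length. Each curve of $\Delta_i$ is determined by the two edges of $C_*$ that it crosses. This bounds the number of states.

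The necklace $T_i^vC_*$ is near $C_*$ if and only if $v$ is moderate. One direction is clear from a drawing. The other follows from the inequality
$$i(T_i^v\nu_e,\nu_e)\ge\sum_j\bigl(|v(j)|-2\bigr)\,i(\nu_e,\gamma_j)^2$$
of \cite[Lemma 4.2]{Iv}, where $\gamma_j$ runs over $\Delta_i$. So $u_iT_i^v$ has controlled size if and only if $v$ is moderate, by Lemma~\ref{lem:size}.

Since $b_i^{-1}T_i^vb_i=T_{i+1}^v$, we have for every $v$
$$b_i^{-1}(u_iT_i^v)b_i\simeq u_{i+1}T_{i+1}^{v+c_i}.$$
For $v=0$ the left side has controlled size, so $c_i$ is moderate. The last claim holds because $b_ix_*$ is near $x_*$.
\end{proof}

The vectors $v_i$ themselves may be enormous. We avoid them by rearranging the route, which changes the conjugating element.

\begin{proposition}\label{prop:reach}
Every Thurston map $f$ of controlled size is linked to a map $f'$ such that $C_*$ is adapted to $\Gamma^*_{f'}$.
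\end{proposition}

\begin{proof}
We construct a route ending with a terminal multicurve. Start with $\Gamma=\emptyset$ and $z=x_*$. Suppose that $\Gamma$ is admissible but not terminal, and that $z\in\T(\Sigma_\Gamma)$ has displacement at most $L$. We move $z$ to a point at which a non-empty admissible multicurve $\Delta$ of $f_\Gamma$ has all its moduli at least $2d$. The displacement stays at most $L$. The lengths of the steps and the increase in depth are at most $P(n,d,L)$.

{\bf Case I.} Some first-return map is a Thurston map with non-empty canonical obstruction. Then the depth is unbounded along the orbit of $z$. So the stopping time in Lemma~\ref{lem:orbit}, with $r=2d$, is finite.

{\bf Case II.} Some first-return map $h$, of period $p$, is a homeomorphism that is neither periodic nor pseudo-Anosov. The corresponding coordinate of $z$ has displacement at most $pL$ under $h$. Apply Lemma~\ref{lem:bers} to it with $r=2d(de^{2L})^n$. The sequence must end with an invariant multicurve.

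Extend each point $w$ of the sequence to $\Sigma_\Gamma$ as follows. Identify the spheres of the cycle by means of the dynamics, and give them $p$ equally spaced points of $[w,hw)$. On the spheres that eventually map to the cycle, pull back. Leave the other coordinates unchanged. The resulting points have displacement at most $L$, and the first is within $P(n,L)$ of $z$. Lemma~\ref{lem:DH} bounds their depth. At the last point, Lemma~\ref{lem:gap} gives $\Delta$. It is admissible because it is generated by Levy cycles.

In both cases, replace $(\Gamma,z)$ by $(\Gamma\cup\Delta,p_\Delta z)$ at the end. By Lemma~\ref{lem:pinch} the displacement grows by at most $c$, and the depth grows by at most $\log(3n)$. After fewer than $n$ such stages, $\Gamma$ is terminal. The displacement has grown by at most $cn$ in total. Each stage has therefore added a controlled amount to the depth, and all the points are tame.

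Replace each point by a necklace near it. At the end of a stage, choose the necklace adapted to $\Delta$, and begin the next stage with its quotient. Lift these necklaces successively to $\Sphere$ by Lemma~\ref{lem:adapted}(ii). This gives a route with $u_0=f$ and $\Gamma_\ell$ terminal.

Whenever a state occurs twice, delete the steps in between. A moderate number of steps remain, so the partial sums of their increments are moderate. By Lemma~\ref{lem:states}, $f$ is linked to $f'=u_\ell T_\ell^v$ for some $v$. This map differs from $a_\ell^{-1}fa_\ell$ by a multitwist along $\Delta_\ell$. Hence $\Delta_\ell$ is terminal for $f'$, and it contains $\Gamma^*_{f'}$.
\end{proof}

\begin{theorem}[Peak Reduction]\label{thm:peak}
There is a polynomial $P$ with the following property. If Thurston maps $f$ and $g$ are equivalent, then there are maps $f=f_0,f_1,\dots,f_\ell\simeq g$ and elementary classes $s_i$ such that
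$$f_{i+1}\simeq s_i^{-1}f_is_i\quad\text{and}\quad\|f_i\|\le P(\|f\|+\|g\|)\quad\text{for all }i.$$
Moreover, one can take $\ell\le\exp P(\|f\|+\|g\|)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:reach} we may assume that $C_*$ is adapted to $\Gamma=\Gamma_f^*$ and to $\Gamma_g^*$. Let $g\simeq a^{-1}fa$. Then $a\Gamma_g^*=\Gamma$, so $aC_*$ is adapted to $\Gamma$. By Proposition~\ref{prop:glue}, both $C_*/\Gamma$ and $aC_*/\Gamma$ are tame for $f_\Gamma$. They are joined by Proposition~\ref{prop:connected}.

Replace the points of the joining sequence by necklaces, and lift these by Lemma~\ref{lem:adapted}(ii), starting from $C_*$. The last lift is near $taC_*$ for some multitwist $t$. Append $taC_*$ and undo $t$ one Dehn twist at a time. We obtain a route from $C_*$ to $aC_*$ with all $\Gamma_i=\Gamma$. We may take $f$ and $g$ as the maps in its first and last states, with zero twist vectors. Then the increments sum to zero.

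Form the graph whose vertices are the states and whose edges are the steps. Since $\Gamma$ is constant, Lemma~\ref{lem:states} allows us to traverse an edge backwards, with the opposite increment. By Lemma~\ref{lem:walk} there is a walk between the same two states, with total increment zero, whose partial sums are all moderate. Hence $f$ and $g$ are linked.

To bound $\ell$, remove repetitions from the sequence $f_i$ and count codes.
\end{proof}

\section{Thurston maps that simulate circuits}
\label{sec:hard}

A \emph{reversible circuit} on $r$ bits is a composition of gates, each of which adds $1$, $\xi_i$ or $\xi_i\xi_j$ modulo $2$ to a bit $\xi_k$ with $k\ne i,j$. It defines a permutation $\Theta$ of $\{0,1\}^r$. Deciding whether two given strings lie in the same cycle of $\Theta$ is PSPACE-hard (Lemma~\ref{lem:circuit}). Fix such a circuit.

Consider the $r+6$ symbols $0,1,\dots,5,\lambda_1,\dots,\lambda_r$. For $\xi\in\{0,1\}^r$, let $\rho_\xi$ be the tuple in which each of the transpositions
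$$(0\,1),\ (1\,2),\ (2\,3),\ (3\,4),\ (4\,5),\ (\lambda_1\,\xi_1),\ \dots,\ (\lambda_r\,\xi_r)$$
appears twice in succession. These transpositions are the edges of a tree. So $\rho_\xi$ is the monodromy of a connected branched cover of the sphere with $N=2r+10$ simple critical values. The cover has genus zero by the Riemann--Hurwitz formula.

The braid group $B_N$ acts on tuples by the Hurwitz action. We denote its standard generators by $s_1,\dots,s_{N-1}$ and its center by $Z$.

\begin{lemma}\label{lem:gates}
One can construct in polynomial time a pure braid $\beta$ such that $\beta\rho_\xi=\rho_{\Theta\xi}$ for all $\xi$.
\end{lemma}

\begin{proof}
Enclose the two points carrying $t_k=(\lambda_k\,\xi_k)$ in a small disc, and drag the disc around a loop that avoids the other points. The monodromy around the disc is trivial. So this pure braid conjugates the two entries $t_k$ by the monodromy of the loop and leaves the other entries unchanged. Thus we can conjugate $t_k$ by any fixed word in the other entries. It remains to find a word for each gate.

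The first five transpositions generate all permutations of $\{0,\dots,5\}$. Let $a\in\{0,1,2,3\}$ and $b\in\{4,5\}$. A suitable conjugate $t_i^{a,b}$ of $t_i$ equals $(\lambda_i\,a)$ if $\xi_i=1$, and $(\lambda_i\,b)$ if $\xi_i=0$. For $a\neq a'$ put
$$w_i(a,a')=t_i^{a,4}\,t_i^{a',5}\,t_i^{a,4}=\begin{cases}(a\,a')&\text{if }\xi_i=1,\\(4\,5)&\text{if }\xi_i=0.\end{cases}$$
Conjugation by $(0\,1)$ adds $1$ to $\xi_k$, and conjugation by $w_i(0,1)$ adds $\xi_i$. The word
$$\bigl(w_i(0,1)\,w_j(0,2)\,w_j(1,3)\bigr)^2$$
equals $(0\,1)(2\,3)$ if $\xi_i=\xi_j=1$, and is trivial otherwise. Conjugation by it adds $\xi_i\xi_j$.
\end{proof}

\begin{lemma}\label{lem:pA}
In Lemma~\ref{lem:gates} one can arrange that $\beta$ is pseudo-Anosov and generates its own centralizer in $B_N/Z$.
\end{lemma}

\begin{proof}
Each $s_i^6$ acts trivially on tuples of transpositions. Replace $s_i^{-1}$ by $s_i^5$ for odd $i$, and $s_i$ by $s_i^{-5}$ for even $i$. Then append positive powers of $s_i^2$ for all odd $i$, and of $s_i^{-6}$ for all even $i$. The braid remains pure, and its action on the tuples $\rho_\xi$ does not change. With polynomially bounded exponents we can arrange two properties of the linking numbers. The numbers $|\lk_{i,i+1}|$ are distinct and exceed all other $|\lk_{i,j}|$, and $\lk_{3,4}-\lk_{1,2}=1$.

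In the double cover branched over the $N$ points, the $s_i$ lift to Dehn twists along a filling chain of curves. All of them occur in $\beta$, the odd ones positively and the even ones negatively. The lift is pseudo-Anosov by Penner's theorem \cite{Pe}, and hence so is $\beta$.

A braid that commutes with $\beta$ modulo $Z$ commutes with $\beta$, as exponent sums show. Its permutation preserves the linking numbers, so it is trivial. The centralizer therefore lies in the pure mapping class group of a sphere, which is torsion-free. It is virtually cyclic because $\beta$ is pseudo-Anosov \cite{Iv}, so it is cyclic. The homomorphism $\lk_{3,4}-\lk_{1,2}$ vanishes on $Z$ and sends $\beta$ to $1$. Hence $\beta$ is a generator.
\end{proof}

Let $g(te^{i\theta})=te^{i\chi(\theta)}$, where $\chi$ is a double cover of the circle that is the identity on $[0,\pi/2]$. Choose a closed disc $W$ in the open first quadrant. Then $g$ is the identity on $W$, and maps one other disc $W'$ onto $W$.

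Let $p$ be the length of the word $\beta$. Place discs $D_1,\dots,D_p$ in a row in $W$, each with $N$ marked points, and also mark $0$ and $\infty$. Let $\psi$ be a homeomorphism supported in $W$ that shifts the discs cyclically and applies one letter of $\beta$ at each step, so that its first return to $D_1$ is $\beta$.

Take the cover with monodromy $\rho_\xi$, branched over the marked points of $D_1$. Remove from its domain the lift of $\Sphere\sm W$ on the sheet $0$. What is left is a disc whose boundary maps homeomorphically onto $\partial W$. Replace $g|_{W'}$ by this map of a disc, and call the result $g_\xi$. Define
$$f_\xi=g_\xi\circ\psi .$$

This is a Thurston map of degree $r+7$ with simple critical points. Its critical values are $0$, $\infty$ and the marked points of $D_1$. So every marked point is postcritical, and the orbifold is hyperbolic.

Choose the base necklace in the closed first quadrant, passing through the discs in order. Then $g_\xi$ is the identity on it, and its image under $\psi$ crosses it polynomially many times. This is the reason for spreading $\beta$ over many discs. A unary code of $f_\xi$ can therefore be written down in polynomial time.

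\begin{proposition}\label{prop:hard}
The maps $f_\xi$ and $f_\eta$ are Thurston equivalent if and only if $\eta=\Theta^k\xi$ for some $k$.
\end{proposition}

\begin{proof}
Suppose $\eta=\Theta^k\xi$, and put $h=\psi^{pk}$. The maps $hg_\xi h^{-1}$ and $g_\eta$ agree outside $W'$. On $W'$ they have the same monodromy $\beta^k\rho_\xi=\rho_\eta$. So they differ by a homeomorphism supported in $W'$, a disc without marked points, and $hg_\xi h^{-1}\simeq g_\eta$. Since $h$ commutes with $\psi$, we get $hf_\xi h^{-1}\simeq f_\eta$.

Conversely, suppose $hf_\xi h^{-1}\simeq f_\eta$. The multicurve $\{\partial W\}$ is admissible for both maps. It decomposes each of them into the homeomorphism $\psi$ and a map with three marked points. By Theorem~\ref{thm:S} it is their canonical obstruction. So $h$ preserves $W$ up to isotopy, and commutes with $\psi$ on the corresponding sphere.

The disc $D_1$ is a pseudo-Anosov component of the canonical reduction of $\psi$. It is the only component that contains critical values lying in $W$. Hence $h$ preserves $D_1$. By Lemma~\ref{lem:pA}, $h$ acts there as some $\beta^k$ modulo $Z$.

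Now $h$ carries the monodromy of $f_\xi$ over $D_1$ to that of $f_\eta$. So $\beta^k\rho_\xi=\rho_{\Theta^k\xi}$ and $\rho_\eta$ are conjugate by a permutation of the sheets. This permutation commutes with $(0\,1),\dots,(4\,5)$, so it fixes $0,\dots,5$. Comparing the remaining entries gives $\Theta^k\xi=\eta$.
\end{proof}

\begin{remark}
The number of steps in Theorem~\ref{thm:peak} cannot be made polynomial. Let $\Theta$ add $1$ to a binary counter with $j$ digits, and let $\xi,\eta$ represent $0$ and $2^{j-1}$. The two maps have size polynomial in $j$. Every conjugating class $h$ acts on $D_1$ as $\beta^k$ with $|k|\ge2^{j-1}$. The translation length of $\beta$ is at least a constant times $1/N$ \cite{Pe2}. Forgetting all marked points except $\infty$ and those of $D_1$, we see that $h^2$ moves $x_*$ by at least a constant times $2^j/N$.
\end{remark}

\section{Complexity of Thurston equivalence}

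\begin{lemma}\label{lem:test}
Given codes of $f$ and $g$ and an elementary class $s$, one can decide in polynomial space whether $g\simeq s^{-1}fs$. One can also compute $M_\Gamma$ in polynomial space for any multicurve $\Gamma$ to which $C_*$ is adapted.
\end{lemma}

\begin{proof}
A crossing in a code is specified by an edge and a binary number. So the necklace can be traced arc by arc in polynomial space. In particular, we can check that a string is a code.

Tracing also gives two translations. It writes $\nu_e$ as a closed path in the dual graph of $f^{-1}(C_*)$. It also writes a closed path in that graph as a word in the free group $\pi_1(\Sphere\sm Q)$, by reading its crossings with the necklace. These paths and words have at most exponential length, and any given letter is computable in polynomial space.

Two words in a free group are conjugate if and only if some cyclic rotations of them are equal in the group. The word problem in free groups is solvable in logarithmic space \cite{LZ}; for uniformity in the rank, embed the group in the free group of rank two. So we can test homotopy of our closed paths in polynomial space, recomputing letters when they are needed. Applied to the lifts of the curves of $\Gamma$, this gives $M_\Gamma$.

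Finally, $g\simeq s^{-1}fs$ if and only if some homeomorphism $\varphi$ with $f\varphi=sg$ is isotopic to $s$ relative to $Q$. There are at most $d$ homeomorphisms satisfying this equation. They are found by comparing monodromies, and each acts on paths in the dual graphs by an explicit substitution. By the Alexander method, it is enough to check that $\varphi=s$ on $Q$ and that $\varphi(\nu_e)$ is homotopic to $s(\nu_e)$ for all $e$.
\end{proof}

We use Savitch's theorem \cite{Sa} that nondeterministic polynomial space equals PSPACE.

\begin{theorem}\label{thm:rational}
Whether a Thurston map is equivalent to a rational map can be decided in polynomial space.
\end{theorem}

\begin{proof}
Suppose $f$ is not a $(2,2,2,2)$-map. By Theorems~\ref{thm:S} and~\ref{thm:T}, it fails to be equivalent to a rational map exactly when it has an obstruction, and then $\Gamma_f$ is one. By Proposition~\ref{prop:reach}, this happens exactly when $f$ is linked to a map with an obstruction to which $C_*$ is adapted. Guess the linking maps one at a time, then guess the multicurve, and check everything by Lemma~\ref{lem:test}. Since PSPACE is closed under complement, this case is done.

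Suppose $f$ is a $(2,2,2,2)$-map. By Theorems~\ref{thm:S} and~\ref{thm:SY}, it is equivalent to a rational map if and only if $\Gamma_f=\emptyset$ and the M\"obius transformation $\alpha$ given by $A$ has a fixed point in $\HH$. We find $\alpha$ from the slopes of the preimages of three curves, which are read from the words in Lemma~\ref{lem:test}. If $\alpha$ has a fixed point, its orbits are bounded, so $\Gamma_f$ contains no balanced curve. We then search as before, this time for a simple obstruction containing a curve that is not balanced.
\end{proof}

\begin{theorem}[Complexity of Thurston Equivalence]\label{thm:main}
Deciding whether two Thurston maps, given by their codes, are Thurston equivalent is PSPACE-complete. It remains PSPACE-complete for unary codes of maps that have hyperbolic orbifold, simple critical points and no marked points outside the postcritical set.
\end{theorem}

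\begin{proof}
Start from the code of $f$. Repeatedly guess an elementary class and a code of polynomial length for the conjugated map, verify the guess by Lemma~\ref{lem:test}, and discard the previous code. Accept on reaching a map isotopic to $g$. By Theorem~\ref{thm:peak}, some run accepts if and only if the maps are equivalent. So the problem is in PSPACE. Hardness follows from Proposition~\ref{prop:hard} and Lemma~\ref{lem:circuit}.
\end{proof}

\appendix
\section{Rearranging walks}

\begin{lemma}\label{lem:walk}
Consider a connected graph with $V$ vertices. Suppose each oriented edge carries a vector in $\Z^k$ of norm at most $B$, and opposite orientations carry opposite vectors. If a walk has total sum zero, then there is a walk with the same endpoints and total sum zero whose partial sums have norm at most $(2k+3)VB$.
\end{lemma}

\begin{proof}
Choose a spanning tree rooted at the starting vertex. Complete each step of the walk, through the tree, to a closed walk at the root. The sums $w_1,\dots,w_\ell$ of these closed walks have norm at most $2VB$. Let $w_0$ be the sum along the path in the tree from the root to the final vertex. Then $|w_0|\le VB$ and $w_0+\dots+w_\ell=0$.

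The Steinitz lemma \cite{GS} says that vectors of norm at most $1$ in $\R^k$ with sum zero can be ordered so that all partial sums have norm at most $k$. Order the $w_i$ in this way, and then move $w_0$ to the end. Concatenate the corresponding walks.
\end{proof}

\section{Reversible circuits}

The following lemma combines known constructions \cite{Be,LMT}; see also \cite{Ep}.

\begin{lemma}\label{lem:circuit}
Given a reversible circuit $\Theta$ and strings $\xi,\eta$, it is PSPACE-hard to decide whether $\eta=\Theta^k\xi$ for some $k$.
\end{lemma}

\begin{proof}
Take a deterministic polynomial space machine with a unique accepting configuration, and let halting configurations be their own successors. Let $T$ be an exponential bound for its running time on a given input. For $t<T$, connect the pair (configuration, $t$) to the pair (successor, $t+1$). This graph is a forest of bounded degree, in which neighbors are computable in polynomial time. The input is accepted if and only if the initial configuration at time $0$ and the accepting configuration at time $T$ lie in the same tree.

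Order the edges at each vertex cyclically. Walking around the trees defines a permutation $\theta$ of the oriented edges, with one cycle for each tree that has an edge. Encode oriented edges by strings of a fixed length, and let $\theta$ fix the other strings. Both $\theta$ and $\theta^{-1}$ are computable in polynomial time.

Computing, copying the result and uncomputing gives reversible circuits for $(\xi,0)\mapsto(\xi,\theta\xi)$ and for $(\xi,\theta\xi)\mapsto(0,\theta\xi)$. Their auxiliary bits start and end at $0$. Follow these circuits by an exchange of the two registers. The result $\Theta$ satisfies $\Theta(\xi,0)=(\theta\xi,0)$.
\end{proof}

\end{document}
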